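\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\St}{\mathbb{S}^2}
\newcommand{\m}{\boldsymbol{m}}
\newcommand{\e}{\boldsymbol{e}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\sg}{\boldsymbol{\sigma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step~#1} (#2):}

\begin{document}

\title[Quantum chiral skyrmions]{Skyrmion phase and topological protection in the spin-$\frac12$ chiral ferromagnet}
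\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spin-$\frac12$ quantum Heisenberg ferromagnet on the square lattice with Dzyaloshinskii-Moriya interaction of small strength $\delta$ in a field $h\delta^2$. Above the critical field $h_c$ of the continuum theory, the polarized state is the exact ground state. For $\frac25\le h<h_c$, every ground state has extensive scalar chirality, so the model has a skyrmion phase. For $h>h_c$ we construct an integer-valued observable that represents the Brouwer degree, and prove that below the energy $4\pi$ it is conserved for times of order $\exp(c/\delta^2)$. These results are uniform in the size of the sample. On a fixed torus, and for most values of a vanishingly small three-spin coupling, there are exact skyrmion eigenstates and the lifetime is infinite.
\end{abstract}

\maketitle

\section{Introduction and main results}

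The continuum theory describes a planar chiral magnet in a field $h>0$ by the energy $E_h=D+H+hV$, where
\[
D(\m)=\frac12\int|\nabla\m|^2,\qquad H(\m)=\int(\m-\e_3)\cdot\nabla\times\m,\qquad V(\m)=\int(1-m_3).
\]
It is defined on $\M=\{\m:\R^2\to\St:\ \m-\e_3\in H^1\}$, whose components are labelled by the degree
\[
Q(\m)=\frac1{4\pi}\int\omega(\m),\qquad\omega(\m)=\m\cdot(\del_1\m\times\del_2\m).
\]
Chiral skyrmions are the minimizers in the class $Q=-1$. Melcher \cite{Melcher} proved that they exist for $h>1$ and have energy below $4\pi$. D\"oring and Melcher \cite{DM} analyzed a family of potentials near the conformal limit. Their functional $E_\eps$ with $p=2$ is, after a dilation, $E_h$ with $h=1/(2\eps)$. For the quartic potential they also showed that the Landau-Lifshitz-Gilbert flow cannot destroy a skyrmion while the energy stays below $4\pi$. Their question on uniqueness and axial symmetry of minimizers has recently been answered in \cite{Duan,Li}, and in \cite{DMSS} for an anisotropy potential.

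Two predictions account for most of the interest in these objects. The first is a \emph{skyrmion phase}: according to the computations of Bogdanov and Hubert \cite{BH}, the ground state has a positive density of skyrmions for about $0.22<h<0.80$. The second is \emph{topological protection}: at higher fields an isolated skyrmion persists although it costs energy. Both predictions are phrased in terms of a continuous unit vector field. The spins of a magnet, however, sit on a lattice and do not commute. Their states have no degree, and they can tunnel through energy barriers. Whether the predictions survive has been studied by effective theories and instanton calculations \cite{TIB,DCG} and numerically on small lattices \cite{Sotnikov,Haller,Salvati}; see the survey \cite{Colloquium}. We know of no rigorous result. This paper proves both for spin $\frac12$, where quantum effects are strongest.

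Let $\T=\R^2/\ell\Z^2$, and let $\T_\delta=\delta\Z^2/\ell\Z^2$, where $\ell/\delta$ is an integer. On $\bigotimes_{x\in\T_\delta}\C^2$ let $\sg_x$ be the vector of Pauli matrices at $x$. With $x_j=x+\delta\e_j$ for $j=1,2$, set
\begin{align*}
\hat D_x&=\sum_j(1-\sg_x\cdot\sg_{x_j}),&
\hat H_x&=-\delta\sum_j\e_j\cdot\bigl((\sg_x-\e_3)\times(\sg_{x_j}-\e_3)\bigr),\\
\hat V_x&=\delta^2(1-\sigma^3_x),&
\hat Q_x&=\frac1{4\pi}\,\sg_x\cdot(\sg_{x_1}\times\sg_{x_2}).
\end{align*}
We write $\hat D=\sum_x\hat D_x$, and so on. The shifts by $\e_3$ cancel in $\hat H$, so
\[
\hat E_h=\hat D+\hat H+h\hat V
\]
is the usual Hamiltonian of a chiral ferromagnet. The scalar chirality $\hat Q$ is the order parameter used in \cite{Sotnikov}. It is neither integer-valued nor conserved. The polarized state $\Omega$, with all spins up, satisfies $\hat E_h\Omega=0$.

The classical ground state energy density is $e(h)=e(h,0)$, where
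\[
e(h,\lambda)=\inf\Bigl\{\frac{E_h(\m)+\lambda Q(\m)}{|S|}:\ S\text{ a square},\ \m\in\M,\ \m=\e_3\text{ outside }S\Bigr\}\le0.
\]
The classical critical field is $h_c=\inf\{h:E_h\ge0\text{ on }\M\}$. Below, ``for $\delta\ll1$ and $\ell\gg1$'' means for $\delta\le\delta_0$ and $\ell\ge\ell_0$, where $\delta_0$ and $\ell_0$ depend only on the fixed parameters. In particular, the thermodynamic limit $\ell\to\infty$ at fixed $\delta$ is included.

\begin{theorem}[Saturation and skyrmion phase]\label{thm:1}
We have $\frac23<h_c\le1$. For every $h>0$, $\ell^{-2}\inf\operatorname{spec}\hat E_h\to e(h)$ as $\delta\to0$ and $\ell\to\infty$. Moreover, there is $c=c(h)>0$ such that for $\delta\ll1$ and $\ell\gg1$:
\begin{enumerate}
\item If $h>h_c$, then $\hat E_h\ge c(\hat D+\hat V)$. Thus $\Omega$ is the unique ground state, and the spectral gap is at least $2c\delta^2$.
\item If $h<h_c$, then $\inf\operatorname{spec}\hat E_h\le-c\ell^2$.
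\item If $\frac25\le h<h_c$, then every normalized ground state $\psi$ satisfies
\[
\la\psi,\hat Q\psi\ra\le-c\ell^2.
\]
\end{enumerate}
\end{theorem}

Linear spin wave theory does not detect this transition, since it gives the gap $2h\delta^2$ for every $h>0$. The calibration and the numerical values in \cite{Duan} indicate that $h_c\approx0.80$ is the field at which an isolated skyrmion has zero energy. We do not use this value.

For $h>h_c$ a skyrmion has an energy of order one, which is enough to create of the order of $\delta^{-2}$ magnons. The next theorem shows that such a decay is extremely slow. Let $\M_0$ consist of the smooth $\m\in\M$ that equal $\e_3$ outside a compact set. For a smooth field $\m$ on $\T$, let $\Omega_{\m}$ be the product state in which the spin at $x$ points along $\m(x)$. To describe general states we use the averages
\[
\hat m(\bs f)=\delta^2\sum_x\bs f(x)\cdot\sg_x,\qquad\bs f\text{ smooth}.
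\]
A probability measure $\mu$ on fields is a \emph{classical limit} of unit vectors $\psi_\delta$ if, along some sequence $\delta\to0$, the expectation of every polynomial in the $\hat m(\bs f)$ tends to the $\mu$-average of the same polynomial in the $\int\bs f\cdot\m$.

\begin{theorem}[Topological protection]\label{thm:2}
Suppose $h>h_c$ and $0<E_*<4\pi$. There is $c>0$ such that for $\delta\ll1$ and $\ell\gg1$ there is a translation invariant, integer-valued observable $\hat q=\sum_kk\,\cP_k$, with spectral projections $\cP_k$, that has the following properties.
\begin{enumerate}
\item For every unit vector $\psi$, every $k\in\Z$ and every $t\in\R$,
\[
\Bigl|\|\cP_ke^{-it\hat E_h}\psi\|^2-\|\cP_k\psi\|^2\Bigr|\le4\|\one(\hat E_h>E_*)\psi\|+(1+|t|)e^{-c/\delta^2}.
\]
\item Let $\m\in\M_0$ with $E_h(\m)<E_*$, and let $\T$ be large enough to contain the support of $\m-\e_3$. Then, with $C$ independent of $\delta$ and $\ell$,
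\[
\|\cP_{Q(\m)}e^{-it\hat E_h}\Omega_{\m}\|^2\ge1-C\delta\qquad\text{for }|t|\le e^{c/(2\delta^2)}.
\]
\item Let $\ell$ be fixed and $\delta\to0$. If unit vectors satisfy $\|\one(\hat E_h>E_*)\psi_\delta\|\to0$ and $\|\cP_k\psi_\delta\|\to1$, then each of their classical limits is carried by the maps $\m\in H^1(\T;\St)$ with $E_h(\m)\le E_*$ and $Q(\m)=k$.
\end{enumerate}
\end{theorem}

For every $h$ there is $\m\in\M_0$ with $Q(\m)=-1$ and $E_h(\m)<4\pi$, by \cite[Lemma~3]{DM} and monotonicity in $h$. So long-lived quantum skyrmions exist at every field above $h_c$. The threshold $4\pi$ is the one that governs the classical flow in \cite{DM}. Above it, a skyrmion can shrink to a point without leaving the sublevel set.

In a finite sample the decay can be suppressed altogether.

\begin{theorem}[Stationary skyrmions]\label{thm:3}
In the setting of Theorem~\ref{thm:2} fix $\ell$, and let $I$ be the infimum of $E_h$ among maps of degree $-1$ on $\T$. Suppose $I<E_0<\min\{E_*,2\pi+I/2\}$. There is $c>0$ such that the following holds for $\delta\ll1$ and all $\lambda\in[-\delta^3,\delta^3]$ outside a set of measure $e^{-c/\delta^2}$.

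The operator $\hat E^\lambda=\hat E_h+\lambda\hat Q$ commutes with an orthogonal projection $\Pi_{\rm sk}\ne0$ such that
\[
\|\Pi_{\rm sk}-\cP_{-1}\one(\hat E^\lambda\le E_0)\|\le e^{-c/\delta^2}.
\]
If $\m:\T\to\St$ is smooth with $Q(\m)=-1$ and $E_h(\m)<E_0$, then
\[
\|\cP_{-1}e^{-it\hat E^\lambda}\Omega_{\m}\|^2\ge1-C(\m)\delta\qquad\text{for all }t\in\R.
\]
\end{theorem}

Admissible levels $E_0$ exist if $E_*$ is close to $4\pi$ and $\ell$ is large. The term $\lambda\hat Q$ serves only to remove accidental resonances, and we do not know whether it can be omitted. We also leave open whether the skyrmion phase has crystalline order, and where its lower boundary lies.

Since the spin is fixed, the large-spin limit of Lieb \cite{Lieb} does not apply. Rigorous spin wave theory at fixed spin, as in \cite{CGS}, concerns small deviations from a uniform state. Here classical behavior comes from the stiffness of the ferromagnet. We extract it by combining limit measures of de Finetti type (cf.\ \cite{LNR}) with the path estimate for transpositions known from hydrodynamic limits \cite{KL}. Convergence of energies alone would leave errors proportional to the volume. The central step, Proposition~\ref{prop:local}, turns a coercive classical inequality into an operator inequality with no error term. It gives both Theorem~\ref{thm:1} and the energy barrier behind Theorem~\ref{thm:2}.

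Several other ideas are borrowed. Lemma~\ref{lem:spiral} uses the null Lagrangians of \cite{Duan,DMSS,Li}, fitted to the spiral instead of the skyrmion. The tunnelling estimate is a many-body version of the method of Agmon and of Combes and Thomas \cite{CT}; for a general theory of metastable many-body states see \cite{YSL}. The removal of resonances by a tiny generic perturbation follows Yin, Nandkishore and Lucas \cite{YNL}.

\subsection*{Outline of the paper}
Section~\ref{sec:bounds} contains classical and quantum energy bounds. In Section~\ref{sec:compactness} we establish the classical limit and prove Theorem~\ref{thm:1}. Section~\ref{sec:dynamics} treats the dynamics. Two constructions for classical fields are deferred to the Appendix.

\subsection*{Notation and preliminaries}
We write $G=D+V$ and $\la A\ra=\la\psi,A\psi\ra$. For a weight or a set $\varphi$, the localized quantities are denoted by $D(\m;\varphi)$, $\hat D(\varphi)=\sum_x\varphi(x)\hat D_x$, and so on. Constants, including those implicit in $\lesssim$, do not depend on $\delta$. They depend on $\ell$ only where $\ell$ is declared fixed. Smooth maps are dense in $H^1(\T;\St)$, and $\M_0$ is dense in $\M$, with an arbitrarily small enlargement of compact supports \cite{SU,Melcher}.

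Let $n_x=\frac12(1-\sigma_x^3)$, and let $T_{xy}$ exchange the spins at $x$ and $y$. Then $P_{x,j}=\frac12(1-T_{xx_j})=\frac14(1-\sg_x\cdot\sg_{x_j})$ projects onto the singlet on the bond $(x,x_j)$. The Pauli relations give
\begin{equation}\label{eq:algebra}
\begin{aligned}
\hat D_x&=4\sum_jP_{x,j},&\hat H_x&=\sqrt8\,\delta\sum_j(a_{x,j}+a_{x,j}^*),\\
\hat V_x&=2\delta^2n_x,&4\pi\hat Q_x&=-8i[P_{x,1},P_{x,2}].
\end{aligned}
\end{equation}
Here $a_{x,j}$ maps $|{\downarrow\downarrow}\ra$ to a unit singlet vector and vanishes on its orthogonal complement. Thus $a_{x,j}=P_{x,j}a_{x,j}n_xn_{x_j}$.

\section{Energy bounds}\label{sec:bounds}

For $0<h\le h_s:=\pi^2/16$ define $p=p(h)\ge0$ by
\[
\int_0^\pi\Lambda\,d\theta=\pi,\qquad\Lambda(\theta)=\sqrt{2p+2h(1-\cos\theta)}.
\]
The number $-p(h)$ is the energy density of the optimal one-dimensional spiral. The function $p$ is continuous, and $p(h_s)=0$. It is convex, because $\int\Lambda$ is concave in $(p,h)$ and increasing in $p$. The first lemma shows that a field can only beat the spiral by carrying degree. The second shows that skyrmions do beat it.

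\begin{lemma}[Lower bound]\label{lem:spiral}
For $0<h\le h_s$ there is $\lambda(h)\in(-4\pi,4\pi)$ such that
\[
E_h(\m)+\lambda(h)Q(\m)\ge-p(h)\,|\{\m\ne\e_3\}|
\]
for all Lipschitz maps $\m$ equal to $\e_3$ outside a compact set. In particular, $e(h,\lambda(h))\ge-p(h)$.
\end{lemma}

\begin{lemma}[Upper bound]\label{lem:upper}
We have $\frac23<h_c\le1$. For all $h$ in a neighborhood of $[\frac25,h_s]$ in $(0,h_s]$, we have $e(h)<-p(h)$ and $\lambda(h)<0$.
\end{lemma}

On the quantum side, the topological bound $D\ge4\pi|Q|$ holds exactly, and the helicity is of higher order near the polarized state.

\begin{lemma}[Operator bounds]\label{lem:operator}
\leavevmode
\begin{enumerate}
\item $\hat D_x\pm4\pi\hat Q_x\ge0$.
\item If $v\in\delta\Z^2$ and $U'$ contains the closed $|v|$-neighborhood of $U$, then
\[
\delta^2\sum_{x\in U}\|(T_{x,x+v}-1)\psi\|^2\le8|v|^2\la\hat D(U')\ra.
\]
\item Let $0\le\varphi\le1$, and let $X$ contain the $1$-neighborhood of its support. For every $\vartheta>0$ and $\delta\ll1$,
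\[
\pm\hat H(\varphi)\le\vartheta\hat D(X)+C_\vartheta\hat V(X)^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:spiral}]
In this proof $s=\sin\theta$ and $c=\cos\theta$. Put
\[
g(\theta)=\int_0^\theta(\Lambda-1),\qquad\tau=\frac{sc+g}{s\Lambda},
\]
so that $g(0)=g(\pi)=0$.

\step{1}{$|\tau|<1$ on $(0,\pi)$}
The functions $u_\pm=s\Lambda\pm(sc+g)$ vanish at $0$ and $\pi$. Using $\Lambda'=hs/\Lambda$, we find
\begin{align*}
u_-'&=(1-c)\bigl[(1+c)(2+h/\Lambda)-\Lambda\bigr],\\
u_+'&=\frac{(1+c)\Lambda}{2h}\bigl[2h-(1-2p/\Lambda^2)(2\Lambda-h)\bigr].
\end{align*}
The first bracket is strictly decreasing. The second is positive as long as $2\Lambda\le h$, and strictly decreasing afterwards. Hence both $u_\pm$ first increase and then decrease, so they are positive on $(0,\pi)$.

\step{2}{Calibration}
Where $\m\ne\pm\e_3$, write locally $\m=(s\,t,c)$ with $t=(\cos\phi,\sin\phi)$, and let $\nu=(\sin\phi,-\cos\phi)$. Set
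\[
a=-\del_\nu\theta,\qquad b=\del_t\theta,\qquad b'=s\,\del_\nu\phi,\qquad d=s\,\del_t\phi.
\]
Then $|\nabla\m|^2=a^2+b^2+b'^2+d^2$, and
\[
\m\cdot\nabla\times\m=-a+cd,\qquad\omega=-ad-bb',\qquad\nabla\times(gt)=-g'a+\tfrac gs\,d.
\]
It follows that
\begin{multline*}
\tfrac12|\nabla\m|^2+\m\cdot\nabla\times\m+h(1-c)+\tau\omega+\nabla\times(gt)\\
=\tfrac12\bigl[(a-\Lambda)^2+d^2-2\tau(a-\Lambda)d\bigr]+\tfrac12\bigl[b^2+b'^2-2\tau bb'\bigr]-p\ \ge\ -p.
\end{multline*}
The field $gt=(g/s)(m_1,m_2)$ is a Lipschitz function of $\m$ and has compact support. On $\{\m=\pm\e_3\}$ all derivatives vanish almost everywhere, so the left side is nonnegative there. Now integrate. The terms $\nabla\times(gt)$ and $\e_3\cdot\nabla\times\m$ have integral zero. The degree formula gives $\int\tau\omega=\lambda Q(\m)$ with $\lambda=\int_{\St}\tau\in(-4\pi,4\pi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
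As observed in \cite{Melcher}, $|H(\m)|\le\|\m-\e_3\|_{L^2}\|\nabla\m\|_{L^2}$, whence $h_c\le1$. Let $\m_*=(\sin\theta\,x^\perp/|x|,\cos\theta)$ with $\theta=\pi(1-|x|/4)_+$. Then $Q(\m_*)=-1$ and
\[
D(\m_*)=\pi\Bigl(\frac{\pi^2}2+\int_0^\pi\frac{\sin^2u}u\,du\Bigr),\quad H(\m_*)=-4\pi^2,\quad V(\m_*)=16\pi\Bigl(1-\frac4{\pi^2}\Bigr).
\]
The integral equals $1.218\ldots$, so
\[
E_h(\m_*)<-(0.4-0.595h)\,|B_4|.
\]
This gives $h_c>\frac23$. Discs can be packed with density $\pi/\sqrt{12}>0.906$, so $e(h)\le-0.906\,(0.4-0.595h)$ for $h\le h_s$. We claim that
\begin{equation}\label{eq:p}
p(h)<0.906\,(0.4-0.595h)\qquad\text{for }\tfrac25\le h\le h_s.
\end{equation}
By convexity it suffices to check the endpoints, and $h=h_s$ is clear. At $h=\frac25$ the right side exceeds $0.1465$. With this number in place of $p$ we have $\Lambda^2=1.093\,(1-y\cos\theta)$, where $y^2<0.536$. The binomial series gives
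\[
\frac1\pi\int_0^\pi\Lambda\ge\sqrt{1.093}\,\Bigl(1-\frac{y^2}{16}-\frac{15}{1024}\,\frac{y^4}{1-y^2}\Bigr)>1.045\cdot0.957>1.
\]
Thus $p(\frac25)<0.1465$, which proves \eqref{eq:p}. By continuity, \eqref{eq:p} holds in a neighborhood of the interval. There $e(h)<-p(h)$, and Lemma~\ref{lem:spiral} applied to $\m_*$ gives $\lambda(h)\le E_h(\m_*)+p(h)|B_4|<0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:operator}]
(1) Singlet projections on adjacent bonds satisfy $\|P_{x,1}P_{x,2}\|=\frac12$. By \eqref{eq:algebra},
\[
4\pi|\la\hat Q_x\ra|\le16|\la P_{x,1}\psi,P_{x,2}\psi\ra|\le8\|P_{x,1}\psi\|\,\|P_{x,2}\psi\|\le\la\hat D_x\ra.
\]

(2) Fix a monotone lattice path from $0$ to $v$. It has $n\le\sqrt2|v|/\delta$ bonds. The operator $T_{x,x+v}$ is a product of transpositions along the translated path, in which each bond occurs at most twice. These are unitary, so $\|(T_{x,x+v}-1)\psi\|\le4\sum_{b\in\text{path}}\|P_b\psi\|$. Squaring and summing over $x$ gives the bound $4n^2\la\hat D(U')\ra$.

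(3) By \eqref{eq:algebra}, with sums over $x\in\operatorname{supp}\varphi$ and $j=1,2$,
\[
|\la\hat H(\varphi)\ra|\le\tfrac\vartheta2\la\hat D(X)\ra+\tfrac4\vartheta\,\delta^2\sum\|n_xn_{x_j}\psi\|^2.
\]
For $z\ne x$ we have $\|n_xn_{x_j}\psi\|\le\|n_xn_z\psi\|+\|(T_{x_jz}-1)\psi\|$. Square this and average over $|z-x_j|\le r$, where $4\delta\le r\le\frac14$. By (2),
\[
\delta^2\sum\|n_xn_{x_j}\psi\|^2\lesssim r^{-2}\la\hat V(X)^2\ra+r^2\la\hat D(X)\ra.
\]
Choose $r$ to be a small multiple of $\min\{\vartheta,1\}$.
\end{proof}

\section{Compactness and proof of Theorem~\ref{thm:1}}\label{sec:compactness}

Let $X$ be either a fixed open square, regarded as a subset of larger tori, or the torus $\T$ with $\ell$ fixed. Let $\mathcal B$ be the set of fields $\m:X\to\R^3$ with $|\m|\le1$. It is compact and metrizable in the weak-$*$ topology. A \emph{polynomial} $F$ on $\mathcal B$ is a polynomial in finitely many integrals $\int\bs f\cdot\m$ with $\bs f\in C_c^\infty(X;\R^3)$. Replacing these by $\hat m(\bs f)$ defines an operator $\hat F$. The order of the factors matters only up to $O(\delta^2)$ in norm.

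More generally, a family $\hat F=\hat F_\delta$ is a \emph{macroscopic observable} with symbol $F\in C(\mathcal B)$ if for every $\eps>0$ there is a polynomial $F_\eps$ with $|F-F_\eps|\le\eps$ and $\limsup_{\delta\to0}\|\hat F-\hat F_\eps\|\le\eps$. An example is $\hat V(X)$. Continuous functions of self-adjoint macroscopic observables are again macroscopic.

\begin{proposition}[Classical limit]\label{prop:limit}
Every sequence of unit vectors with $\delta\to0$ has a subsequence along which $\la\hat F\ra\to\int F\,d\mu$ for all macroscopic observables, where $\mu$ is a probability measure on $\mathcal B$. If $\la\hat D(X)\ra$ is bounded, then $\mu$ is carried by $H^1(X;\St)$, and for $0\le\varphi\in C_c^\infty(X)$ and $|\lambda|\le4\pi$,
\begin{align*}
\lim\la\hat H(\varphi)\ra&=\int H(\m;\varphi)\,d\mu,\\
\liminf\la(\hat D+\lambda\hat Q)(\varphi)\ra&\ge\int(D+\lambda Q)(\m;\varphi)\,d\mu.
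\end{align*}
\end{proposition}

We first draw the consequences. For $R\ge2$ let
\[
S_R=(-R,R)^2,\qquad X=S_{R+2},\qquad Z=X\setminus\overline{S_{R-1}},
\]
and fix $\varphi\in C_c^\infty(S_{R+1};[0,1])$ with $\varphi=1$ on $S_R$. By Lemma~\ref{lem:cutoff} in the Appendix, every $\m\in H^1(X;\St)$ has a cut-off $\bs w\in\M$ with $\bs w=\m$ on $S_R$, $\bs w=\e_3$ outside $S_{R+1}$, and $G(\bs w;Z)\lesssim G(\m;Z)$. Hence, uniformly in $R$,
\begin{equation}\label{eq:compare}
|W(\m;\varphi)-W(\bs w)|\lesssim G(\m;Z)\qquad\text{for }W\in\{D,H,V,Q\}.
\end{equation}
Also $G(\m;X)\le G(\bs w)+G(\m;Z)$.

\begin{proposition}[Local operator inequality]\label{prop:local}
Fix $R$, positive numbers $\alpha,\beta,K,\eta$, and $|\lambda|<4\pi\alpha$. Let $\hat\Phi$ be a self-adjoint macroscopic observable on $X$ that commutes with $\hat V(X)$ and satisfies $\hat\Phi\le C\hat V(X)^2$. Suppose that for all $\m\in H^1(X;\St)$,
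\[
A(\m):=(\alpha D+\lambda Q+H+\beta V)(\m;\varphi)+KG(\m;Z)-\Phi(\m)\ge\eta\,G(\m;X).
\]
Then the corresponding operator satisfies $\hat A\ge0$ for $\delta\ll1$ and $\ell\ge2R+6$.
\end{proposition}

\begin{proof}
Write $v=\hat V(X)$.

\step{1}{Few reversed spins}
By parts (1) and (3) of Lemma~\ref{lem:operator},
\begin{equation}\label{eq:apriori}
\hat A\ge2c\,\hat G(X)-Cv^2
\end{equation}
for some $c>0$. With $\eps=c/C$, we get $\la\hat A\ra\ge c\la v\ra$ on the range of $\one(v\le\eps)$.

\step{2}{Many reversed spins}
For $\delta\ll1$, all unit vectors in the range of $\one(v\ge\eps/2)$ satisfy $\la\hat A\ra\ge\eta\eps/4$. Otherwise take a sequence of counterexamples with $\delta\to0$. Since $\|v\|$ is bounded, \eqref{eq:apriori} bounds $\la\hat D(X)\ra$. Proposition~\ref{prop:limit}, with $\one_Z$ approximated from below, gives the contradiction
\[
\tfrac{\eta\eps}4\ge\int A\,d\mu\ge\eta\int V(\m;X)\,d\mu=\eta\lim\la v\ra\ge\tfrac{\eta\eps}2.
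\]

\step{3}{Gluing}
Choose smooth $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ on $(-\infty,\eps/2]$ and $\chi_1=0$ on $[\eps,\infty)$. With $\chi_i=\chi_i(v)$, the IMS formula reads
\[
\hat A=\sum_i\chi_i\hat A\chi_i+\frac12\sum_i[\chi_i,[\chi_i,\hat A]].
\]
By Steps 1 and 2, the first sum is at least $c'\one(v>\eps/4)$ with $c'>0$. Apart from $\hat\Phi$, the operator $\hat A$ consists of $O(\delta^{-2})$ bounded terms, each of which changes $v$ by at most $6\delta^2$. Their double commutators have norm $O(\delta^4)$ and vanish on the range of $\one(v\le\eps/4)$. So the second sum is at least $-C\delta^2\one(v>\eps/4)$, and the first sum absorbs it.
\end{proof}

\begin{proposition}[Global operator inequality]\label{prop:global}
Suppose $0<h'<h$, $|\lambda|<4\pi$ and $t>1$. There is $\eta>0$ such that for $\delta\ll1$ and $\ell\gg1$,
\[
\hat E_h+\lambda\hat Q\ge\eta\,\hat G+t^2e(h',\lambda)\,\ell^2.
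\]
\end{proposition}

\begin{proof}
Write $e'=e(h',\lambda)\le0$. We may decrease $t$ so that $th'<h$. Let $\bs w=\e_3$ outside a square $S$. Apply the definition of $e'$ to $\bs w(\cdot/t)$ and divide by $t$. This gives $\bigl(t^{-1}(D+\lambda Q)+H+th'V\bigr)(\bs w)\ge te'|S|$. Since $D\ge4\pi|Q|$, for small $\eta>0$ we obtain
\begin{equation}\label{eq:scaled}
(E_h+\lambda Q)(\bs w)\ge4\eta\,G(\bs w)+te'|S|.
\end{equation}
By \eqref{eq:compare} there is $K$, independent of $R$, such that
\[
A(\m)=(E_h+\lambda Q-3\eta G)(\m;\varphi)+KG(\m;Z)-te'|X|\ge\eta\,G(\m;X).
\]
Proposition~\ref{prop:local}, with the constant $\Phi=te'|X|\le0$, gives $\hat A\ge0$. Sum over all lattice translates and divide by $\sum_x\varphi(x)$:
\[
\hat E_h+\lambda\hat Q\ge(3\eta-CK/R)\,\hat G+(1+C/R)\,te'\ell^2.
\]
It remains to fix $R$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
The bounds on $h_c$ are in Lemma~\ref{lem:upper}. The function $e$ is finite and concave, hence continuous on $(0,\infty)$. It vanishes exactly for $h\ge h_c$.

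Proposition~\ref{prop:global} with $\lambda=0$, $h'\nearrow h$ and $t\searrow1$ gives the lower bound on the ground state energy. For the upper bound, let $\m\in\M_0$ equal $\e_3$ outside a square $S$, and place as many disjoint copies of $S$ in $\T$ as a grid allows. The associated product state has energy $E_h(\m)+O(\delta)$ per copy. This proves the convergence and (2). Claim (1) is Proposition~\ref{prop:global} with $h'=h_c$ and $\lambda=0$.

For (3), take $h'=h_s$ if $h>h_s$, and otherwise take $h'<h$ close to $h$. By Lemmas~\ref{lem:spiral} and~\ref{lem:upper}, $\lambda=\lambda(h')$ is negative and $e(h',\lambda)\ge-p(h')>e(h)$. Choose $t>1$ with $t^2e(h',\lambda)>e(h)$. In a ground state,
\[
\lambda\la\hat Q\ra\ge t^2e(h',\lambda)\ell^2-\la\hat E_h\ra=\bigl(t^2e(h',\lambda)-e(h)-o(1)\bigr)\ell^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
\step{1}{The measure}
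Bounded sequences of operators, modulo those that tend to zero in norm, form a $C^*$-algebra. In it the $\hat m(\bs f)$ generate a separable commutative unital subalgebra. Since $\limsup\|\hat m(\bs f)\|\le\|\bs f\|_{L^1}$, every character of this subalgebra has the form $\hat m(\bs f)\mapsto\int\bs f\cdot\m$ with $\m\in\mathcal B$. Along a subsequence the expectations converge to a state on it. The theorems of Gelfand and Riesz provide $\mu$.

\step{2}{Three-spin correlations}
From now on $\la\hat D(X)\ra$ is bounded. A \emph{test operator} $A(x,\m)$ is a finite sum of terms $\varphi(x)F(\m)B$, where $\varphi\in C_c^\infty(X)$, $F$ is a polynomial, and $B$ acts on three spins $\sg_0,\sg_1,\sg_2$. Its quantization $\hat A_x$ is the sum of the terms $\varphi(x)B_x\hat F$, where $B_x$ acts at $x_0=x,x_1,x_2$. As $[B_x,\hat F]=O(\delta^2)$, quantization respects products and adjoints up to $O(\delta^2)$. With $\varrho=\frac12(1+\m(x)\cdot\sg)$ we claim
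\begin{equation}\label{eq:local}
\delta^2\sum_x\la\hat A_x\ra\to\iint\operatorname{tr}(A\varrho^{\otimes3})\,dx\,d\mu.
\end{equation}

It suffices to treat one term in which $B$ is a tensor product of Pauli matrices and identities. Let $z_0,z_1,z_2$ be three further distinct sites, let $B_z$ act there, and put $U=\prod_iT_{x_iz_i}$. Then $B_x=UB_zU$ and $[U,\hat F]=O(\delta^2)$. Thus
\[
|\la B_x\hat F\ra-\la B_z\hat F\ra|\lesssim\delta^2+\sum_i\|(T_{x_iz_i}-1)\psi\|.
\]
Average the $z_i$ independently with weights $\delta^2\rho_r(x-z_i)$, where $\rho_r$ is a mollifier of small radius $r$. Coinciding sites have total weight $o(1)$. By Lemma~\ref{lem:operator}(2), the left side of \eqref{eq:local} changes by $O(r)+o(1)$. It becomes the expectation of a macroscopic observable. The symbol of this observable is $\int\operatorname{tr}(A\varrho^{\otimes3})\,dx$, with $\rho_r*\m$ in place of $\m$ in $\varrho$. Letting $\delta\to0$ and then $r\to0$ proves \eqref{eq:local}.

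For $B=1-\sg_0\cdot\sg_1$ and $F=1$ the left side tends to zero. So $|\m|=1$ almost everywhere, and $\varrho^{\otimes3}$ projects onto the vector $\Psi$ with three spins along $\m(x)$.

\step{3}{Gradients}
Let $\sN$ project onto the orthogonal complement of the symmetric tensors in $(\C^2)^{\otimes3}$. The symmetric tensors form the kernel of $\hat D_x$, so $\sN_x\lesssim\hat D_x$. Put
\[
J_\delta(A)=\delta\sum_x\Re\la\sN_x\psi,\hat A_x\psi\ra.
\]
By the Cauchy-Schwarz inequality and \eqref{eq:local},
\begin{equation}\label{eq:J}
\limsup|J_\delta(A)|\lesssim\|\sN A\Psi\|_{L^2(dx\,d\mu)}.
\end{equation}
If $B$ is self-adjoint and odd under a transposition, then $(1-\sN)B(1-\sN)=0$, that is, $\sN B+B\sN=B+\sN B\sN$. For $A=\varphi FB$ with $\varphi$ and $F$ real, this gives
\begin{equation}\label{eq:odd}
2J_\delta(A)=\delta\sum_x\Re\la\hat A_x\ra+O(\delta).
\end{equation}
A \emph{test field} $\bs q(x,\m)$ is a finite sum of terms $\varphi(x)F(\m)\e_i$ with $\varphi,F$ real. Test fields are dense in $L^2(dx\,d\mu;\R^3)$. By \eqref{eq:odd} and summation by parts,
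\[
J_\delta\bigl(\bs q\cdot(\sg_j-\sg_0)\bigr)\to-\frac12\iint\m\cdot\del_j\bs q\,dx\,d\mu.
\]
Together with \eqref{eq:J}, this shows that $\nabla\m\in L^2(dx\,d\mu)$.

Let $\Gamma(\bs p)=\frac12\sum_j\bs p_j\cdot\sg_j$. If $\bs p_j\perp\m(x)$, then $(1+t\Gamma(\bs p))\Psi$ agrees up to $O(t^2)$ with the product state whose spins point along $\m$, $\m+t\bs p_1$ and $\m+t\bs p_2$. Let $\mathcal Y$ be the two-dimensional space of vectors in the range of $\sN$ that have exactly one spin reversed relative to $\m(x)$. We claim that
\begin{equation}\label{eq:gradient}
J_\delta(A)\to\iint\Re\la\sN\Gamma(\nabla\m)\Psi,A\Psi\ra\,dx\,d\mu\qquad\text{if }\sN A\Psi\in\mathcal Y\text{ a.e.}
\end{equation}
For $A=\sum_j\bs q_j\cdot(\sg_j-\sg_0)$ the integrand is $\frac12\sum_j\bs q_j\cdot\del_j\m$, so this case has just been proved. The map $(\bs q_1,\bs q_2)\mapsto\sum_j\bs q_j\cdot(\sg_j-\sg_0)\Psi$ is a real isomorphism from $(\m(x)^\perp)^2$ onto $\mathcal Y$, with bounds independent of $\m(x)$. Hence a general $\sN A\Psi\in\mathcal Y$ is an $L^2$-limit of such vectors with test fields $\bs q_j$. Now \eqref{eq:gradient} follows from \eqref{eq:J}.

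\step{4}{Conclusion}
The operator $B=\e_j\cdot((\sg_0-\e_3)\times(\sg_j-\e_3))$ is odd under a transposition. So $B\Psi$ is orthogonal to the symmetric tensors, and it has no component with both spins $0$ and $j$ reversed. Thus $B\Psi\in\mathcal Y$. Differentiating the expectation of $B$ in the product state above gives
\[
2\Re\la\Gamma(\nabla\m)\Psi,B\Psi\ra=\e_j\cdot\bigl((\m-\e_3)\times\del_j\m\bigr).
\]
The sum over $j$ is $-(\m-\e_3)\cdot\nabla\times\m$. So \eqref{eq:odd} and \eqref{eq:gradient} give the convergence of $\la\hat H(\varphi)\ra$.

Next let $B_x=\hat D_x+\lambda\hat Q_x$. This operator is nonnegative and rotation invariant, and $B=\sN B\sN$. Hence $B\Gamma(\bs p)\Psi\in\mathcal Y$ for all test fields $\bs p_j$. With $\hat\Gamma_x$ the quantization of $\Gamma(\bs p)$, positivity gives
\[
\la B_x\ra\ge2\delta\Re\la B_x\hat\Gamma_x\ra-\delta^2\la\hat\Gamma_x^*B_x\hat\Gamma_x\ra.
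\]
Sum against $\varphi$, use \eqref{eq:local} and \eqref{eq:gradient}, and let $\bs p\to\nabla\m$ in $L^2(dx\,d\mu)$. We obtain
\[
\liminf\sum_x\varphi(x)\la B_x\ra\ge\iint\varphi\,\la\Gamma(\nabla\m)\Psi,B\,\Gamma(\nabla\m)\Psi\ra\,dx\,d\mu.
\]
Since $B\Psi=0$, the last bracket is the coefficient of $t^2$ in the product state expectation of $B$. This coefficient is $\frac12|\nabla\m|^2+\frac\lambda{4\pi}\omega(\m)$.
\end{proof}

\section{The dynamic problem and proofs of Theorems~\ref{thm:2} and~\ref{thm:3}}\label{sec:dynamics}

Fix $h>h_c$ and $0<E_*<4\pi$. Write $\hat E=\hat E_h$ and $\gamma=(4\pi-E_*)/6$. Throughout, $\delta\ll1$ and $\ell\gg1$. We have
\begin{equation}\label{eq:coercive}
\hat E\gtrsim\hat G,\qquad E_h\gtrsim G\quad\text{on }\M\text{ and on }H^1(\T;\St).
\end{equation}
The first bound is Theorem~\ref{thm:1}(1). The second follows on $\M$ from \eqref{eq:scaled}, and on $\T$ by testing the first with product states.

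\subsection*{The charge operator}
Lemma~\ref{lem:charge} in the Appendix provides a mollifier $\rho\in C_c^\infty(B_{1/2})$ and a real polynomial $f$ such that
\begin{equation}\label{eq:F}
F(\m)=\int f(|\bs u|^2,u_3)\,(1-u_3)\,\omega(\bs u)\,dy,\qquad\bs u=\rho*\m,
\end{equation}
satisfies, on $\M$ and on $H^1(\T;\St)$,
\begin{equation}\label{eq:FQ}
|F(\m)-Q(\m)|\le\frac{E_h(\m)}{16\pi}<\frac14\qquad\text{if }E_h(\m)\le E_*+5\gamma.
\end{equation}
Writing $1-u_3=\rho*(1-m_3)$, expand the integrand as a sum of multiple integrals over points $z_1,\dots,z_k\in B_{1/2}(y)$. Replace all integrals by Riemann sums over $\T_\delta$, replace $\m(z)$ by $\sg_z$, and omit the terms in which two of the $z_i$ coincide. This defines a self-adjoint, translation invariant operator $\hat F$. We set
\[
\hat q=\lfloor\hat F+\tfrac12\rfloor.
\]
Let $\hat F(U)$ be the part of $\hat F$ with $y\in U$. The omitted terms have norm $O(\delta^2)$ per unit area. So for a fixed square or torus $U$, the operator $\hat F(U)$ is macroscopic with symbol $F(\cdot\,;U)$.

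Grouping the terms by $Y=\{z_1,\dots,z_k\}$ gives $\hat F=\sum_Y\hat F_Y$, where $|Y|\le d$ for a fixed $d$. The kernels are bounded and Lipschitz. Hence, for $z\ne z'$ and any nearest neighbor transposition $T$,
\begin{equation}\label{eq:kernel}
\sum_{Y\ni z}\|\hat F_Y\|\lesssim\delta^2,\qquad\sum_{Y\ni z,z'}\|\hat F_Y\|\lesssim\delta^4,\qquad\sum_Y\|\hat F_Y-T\hat F_{T(Y)}T\|\lesssim\delta^3.
\end{equation}
The first two bounds also hold for $\hat F(U)$. Every term is invariant under spin rotations about $\e_3$. It contains a factor $n_z$ and a triple product of three other spins, so it vanishes unless at least two spins in $Y$ point down. Consequently, if $U'$ contains the $\frac12$-neighborhood of $U$,
\begin{equation}\label{eq:FV}
[\hat F(U),\hat V(U')]=0,\qquad|\hat F(U)|\lesssim\hat V(U'),\qquad|\hat F(U)|\lesssim\hat V(U')^2.
\end{equation}

\subsection*{The energy barrier}

\begin{proposition}\label{prop:barrier}
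There is $M$ such that $\hat E+M(\hat F-\xi)^2\ge E_*+3\gamma$ for all $\xi\in\Z+\frac12$.
\end{proposition}

\begin{proof}
\step{1}{One square}
Let $E_2=E_*+4\gamma$ and $\bs w\in\M$. If $E_h(\bs w)\le E_2+\gamma$, then $2E_2\dist(F(\bs w),\Z)\le\frac12E_h(\bs w)$ by \eqref{eq:FQ}. Otherwise $2E_2\dist(F(\bs w),\Z)\le E_2\le\frac{E_2}{E_2+\gamma}E_h(\bs w)$. In both cases \eqref{eq:coercive} gives
\[
E_h(\bs w)-2E_2\dist(F(\bs w),\Z)\ge\eta\,G(\bs w)
\]
with a fixed $\eta>0$. The integrand of $F$ is bounded by $C\rho*|\nabla\m|^2$. So the cut-off $\bs w$ of a map $\m\in H^1(X;\St)$ satisfies $|F(\m;S_R)-F(\bs w)|\lesssim G(\m;Z)$. By \eqref{eq:compare} and \eqref{eq:FV}, Proposition~\ref{prop:local} applies with $\hat\Phi=2E_2\dist(\hat F(S_R),\Z)$ and with $K$ independent of $R$. It gives
\begin{equation}\label{eq:box}
2E_2\dist(\hat F(S_R),\Z)\le\hat E(\varphi)+K\hat G(Z).
\end{equation}

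\step{2}{Summation}
For $\ell\ge R^2$ choose a grid of lattice points $y_i$ such that the squares $y_i+X$ are disjoint, and such that the complement $U$ of $\bigcup_i(y_i+S_{R-1})$ contains a fraction $O(1/R)$ of the sites. The operators $\hat F(y_i+S_R)$ commute with each other. Let $\hat F'$ be their sum. The distance to $\Z$ is subadditive, and $\dist(t,\Z)\ge\frac12-|t-\xi|$. For a unit vector $\psi$, \eqref{eq:box} therefore gives
\[
E_2\bigl(1-2\la|\hat F'-\xi|\ra\bigr)\le\sum_i\la\hat E(\varphi(\cdot-y_i))+K\hat G(y_i+Z)\ra.
\]
We average over all lattice translations of the grid. By \eqref{eq:coercive}, the right side becomes at most $(1+C/R)\la\hat E\ra$.

On the left, decompose $\psi=\sum_v\psi_v$ into eigenvectors of $\hat V$ with eigenvalues $v$. Since $\hat F$ and $\hat F'$ commute with $\hat V$, \eqref{eq:FV} gives
\[
\la|\hat F'-\xi|\ra\le\sum_v\|\psi_v\|\bigl(\|(\hat F-\xi)\psi_v\|+C\|\hat V(U)\psi_v\|\bigr).
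\]
The translation average of $\hat V(U)^2\le\hat V\hat V(U)$ is at most $C\hat V^2/R$. So the average of $\la|\hat F'-\xi|\ra$ is at most $\|(\hat F-\xi)\psi\|+CR^{-1/2}\la\hat V\ra$. Altogether,
\[
E_2\bigl(1-2\|(\hat F-\xi)\psi\|\bigr)\le(1+CR^{-1/2})\la\hat E\ra.
\]
Fix $R$ large and apply Young's inequality.
\end{proof}

\subsection*{Tunnelling estimates}
Fix $\xi\in\Z+\frac12$ and put $\Theta=\delta^{-2}(\hat F-\xi)$. Let $B_x$ stand for any of the five operators $P_{x,j}$, $\delta a_{x,j}$, $\delta n_x$. By \eqref{eq:algebra}, $\hat E$ and $\hat Q$ are linear combinations of sums $\sum_xB_x^*B_x'$ with coefficients independent of $\delta$. Moreover, $\sum_x\|B_x\psi\|^2\lesssim\la\hat G\ra$.

\begin{lemma}\label{lem:analytic}
For small real $s$, the operators $R_x(s)=e^{s\Theta}B_xe^{-s\Theta}-B_x$ satisfy
\[
\sum_x\|R_x(s)\psi\|^2\lesssim s^2\la\hat V\ra.
\]
\end{lemma}

\begin{proof}
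Say that an operator has type $(k,b)$ if it is a sum of operators $A_Y$ with $\sum\|A_Y\|\le b$, each of which acts on a set $Y$ of at most $k$ sites and annihilates $\Omega$. Such a term obeys $\|A_Y\psi\|^2\le\|A_Y\|^2\sum_{z\in Y}\la n_z\ra$. By Minkowski's inequality, the lattice translates $A_x$ of an operator of type $(k,b)$ satisfy
\begin{equation}\label{eq:type}
\sum_x\|A_x\psi\|^2\le kb^2\delta^{-2}\la\hat V\ra.
\end{equation}
The commutator $[\Theta,B_x]$ has type $(d+2,C\delta)$. For $B_x=P_{x,j}$ this follows from the third bound in \eqref{eq:kernel}, and otherwise from the first. By the first bound, a further commutator with $\Theta$ turns type $(k,b)$ into type $(k+d,Ckb)$. The $n$-fold commutator thus has type $(nd+2,\delta C^nn!)$. Insert this and \eqref{eq:type} into the exponential series for $R_x(s)$.
\end{proof}

For small $s>0$ we use the step function and the weight
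\[
\sS=(1+e^{2s\Theta})^{-1},\qquad\sW=(2\cosh s\Theta)^{-1}.
\]

\begin{proposition}\label{prop:agmon}
There are $s,c>0$ such that $\Pi=\one(\hat E\le E_*)$ satisfies
\[
\|\sW\Pi\|+\|\hat G^{1/2}\sW\Pi\|\le e^{-c/\delta^2}.
\]
\end{proposition}

\begin{proof}
Since $\sW e^{-s\Theta}=\sS$ and $\sW e^{s\Theta}=1-\sS$, we have
\begin{align*}
\sW B_x\sW^{-1}-B_x&=\sS R_x(s)+(1-\sS)R_x(-s),\\
\sW^{-1}B_x\sW-B_x&=R_x(s)(1-\sS)+R_x(-s)\sS.
\end{align*}
As $0\le\sS\le1$ commutes with $\hat V$, both differences obey the bound of Lemma~\ref{lem:analytic}. Now $\sW B_x^*B_x'\sW^{-1}=(\sW^{-1}B_x\sW)^*(\sW B_x'\sW^{-1})$, and therefore
\[
|\la\sW\hat E\sW^{-1}-\hat E\ra|\lesssim s\la\hat G\ra\lesssim s\la\hat E\ra.
\]
Define $\eps>0$ by $M\eps^2=\gamma$, and put $\mathcal U=M(\hat F-\xi)^2\,\one(|\hat F-\xi|\ge\eps)$. Proposition~\ref{prop:barrier} gives $\hat E+\mathcal U\ge E_*+2\gamma$. We fix $s$ so small that $\mathcal K=\sW(\hat E+\mathcal U)\sW^{-1}$ satisfies
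\begin{equation}\label{eq:accretive}
\Re\mathcal K\ge(1-Cs)(\hat E+\mathcal U)\ge E_*+\gamma.
\end{equation}
The identity $\mathcal K\sW\Pi-\sW\Pi\hat E=\sW\mathcal U\Pi$ then implies
\[
\sW\Pi=\int_0^\infty e^{-t\mathcal K}\,\sW\mathcal U\,\Pi e^{t\hat E}\,dt,\qquad\|\sW\Pi\|\le\frac{\|\sW\mathcal U\|}\gamma\le e^{-s\eps/\delta^2}.
\]
The same identity gives $\|\mathcal K\sW\Pi\|\lesssim e^{-s\eps/\delta^2}$. Since $\hat G\lesssim\Re\mathcal K$, the second bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
\step{1}{Conservation}
We have
\[
[\hat E,\sS]=\sS[e^{2s\Theta},\hat E]\sS=\sW\bigl(e^{s\Theta}\hat Ee^{-s\Theta}-e^{-s\Theta}\hat Ee^{s\Theta}\bigr)\sW.
\]
By Lemma~\ref{lem:analytic}, $|\la[\hat E,\sS]\ra|\lesssim\|\hat G^{1/2}\sW\psi\|^2$. Also $|\sS-\one(\hat F<\xi)|\le\sW$. For $\psi=\Pi\psi$ with $\|\psi\|\le1$, Proposition~\ref{prop:agmon} thus shows that $\la\one(\hat F<\xi)\ra$ changes by at most $C(1+|t|)e^{-c/\delta^2}$ in time $t$. Taking $\xi=k\pm\frac12$ and decreasing $c$ proves (1) for such $\psi$. In general, replacing $\psi$ by $\Pi\psi$ changes each of the two probabilities by at most $2\|(1-\Pi)\psi\|$.

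\step{2}{Product states}
We claim that
\begin{equation}\label{eq:variance}
\|(\hat F-F(\m))\Omega_{\m}\|+\|(\hat E-E_h(\m))\Omega_{\m}\|\le C(\m)\,\delta.
\end{equation}
Terms located away from the support of $\m-\e_3$ annihilate $\Omega_{\m}$, so the constant does not depend on $\ell$. The bound for $\hat F$ follows from $\|(\hat m(\bs f)-\int\bs f\cdot\m)\Omega_{\m}\|=O(\delta)$.

For $\hat E$, expand $\hat E\Omega_{\m}$ according to the spins that are reversed relative to $\m$. The coefficient of $\Omega_{\m}$ is $E_h(\m)+O(\delta)$. The amplitude for one reversed spin is bounded by a second difference of $\m$, plus $\delta$ times a first difference, plus $h\delta^2$. It is thus $O(\delta^2)$. The amplitude for two neighbors $x,y$ involves $\bs\zeta_x\cdot\bs\zeta_y$ and $\delta\,\bs\zeta_x\times\bs\zeta_y$, where $\bs\zeta_x=\la-\m(x)|\sg|\m(x)\ra$. These are $O(\delta^2)$ as well, because $\bs\zeta_x\cdot\bs\zeta_x=0$ and $\bs\zeta_y=\bs\zeta_x+O(\delta)$ for a suitable choice of phase. There are $O(\delta^{-2})$ such orthogonal terms, which proves \eqref{eq:variance}.

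By \eqref{eq:FQ} and Chebyshev's inequality, $(1-\Pi)\Omega_{\m}$ and $(1-\cP_{Q(\m)})\Omega_{\m}$ have norm $O(\delta)$. So (2) follows from (1).

\step{3}{Classical limits}
Let $\ell$ be fixed, and let $g$ be a real polynomial on $\mathcal B$ with $\int g^2d\mu>0$. By \eqref{eq:algebra}, each local term of $\hat E$ commutes with $\hat m(\bs f)$ up to $O(\delta^3)$. Hence $\|[\hat E,\hat g]\|=O(\delta)$, and Fourier inversion gives $\|[\chi(\hat E),\hat g]\|\to0$ for $\chi\in C_c^\infty(\R)$.

Take $\chi=1$ on $[0,E_*]$ and $\chi=0$ beyond $E_*+\eps$. Then $\chi(\hat E)\hat g\psi_\delta=\hat g\psi_\delta+o(1)$. After normalization, these vectors have energy at most $E_*+\eps$, and their classical limit is proportional to $g^2\mu$. Proposition~\ref{prop:limit} shows that $\mu$ is carried by $H^1(\T;\St)$ and, as $\eps\to0$, that
\[
\int g^2E_h\,d\mu\le E_*\int g^2\,d\mu.
\]
Since $g$ is arbitrary, $E_h\le E_*$ almost surely. Thus $|F-Q|<\frac14$ almost surely, by \eqref{eq:FQ}. The distribution of $\hat F$ converges weakly to that of $F$, so $|F-k|\le\frac12$ almost surely. Hence $Q=k$.
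\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Here $\ell$ is fixed, so $\|\hat F\|\lesssim1$, $\|\hat G\|\lesssim\delta^{-2}$ and $\|\lambda\hat Q\|\lesssim\delta$. Put
\[
\tilde E^\lambda=\sum_k\cP_k\hat E^\lambda\cP_k,\qquad\Pi^\lambda=\one(\hat E^\lambda\le E_*),\qquad\tilde\Pi^\lambda=\one(\tilde E^\lambda\le E_*).
\]

\step{1}{Decoupling}
After decreasing $s$, \eqref{eq:accretive} holds with $\hat E^\lambda$ in place of $\hat E$. The lower bound $E_*+\gamma$ then also holds for $\tilde E^\lambda$, since the $\cP_k$ commute with $\sW$ and $\mathcal U$. The proof of Proposition~\ref{prop:agmon} shows that $\|\sW\Pi^\lambda\|$ and $\|\sW\tilde\Pi^\lambda\|$ are exponentially small. With $\cP_-=\one(\hat F<\xi)$ and $\cP_+=1-\cP_-$, we have
\[
\cP_\pm\hat E^\lambda\cP_\mp=\cP_\pm e^{\mp s\Theta}\bigl(e^{\pm s\Theta}\hat E^\lambda e^{\mp s\Theta}\bigr)e^{\pm s\Theta}\cP_\mp.
\]
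The first factor is a contraction, the middle one has norm $O(\delta^{-2})$ by Lemma~\ref{lem:analytic}, and $0\le e^{\pm s\Theta}\cP_\mp\le2\sW$. Only boundedly many $\xi$ matter, and $\hat E^\lambda-\tilde E^\lambda=\sum_k\cP_k[\cP_k,\hat E^\lambda]$. Thus
\begin{equation}\label{eq:decouple}
\|(\hat E^\lambda-\tilde E^\lambda)\Pi^\lambda\|+\|(\hat E^\lambda-\tilde E^\lambda)\tilde\Pi^\lambda\|\le\kappa:=e^{-c'/\delta^2}.
\end{equation}

\step{2}{Counting states}
By \eqref{eq:coercive} and \eqref{eq:decouple}, $\la\hat D\ra\le C$ for unit vectors in the ranges of $\Pi^\lambda$ and $\tilde\Pi^\lambda$. Let $L=\ell/\delta$. Divide the lattice into blocks of $b\times b$ sites, leaving at most $2bL$ sites over. For some $\gamma_b>0$, the operator $\hat D$ dominates $\gamma_b$ times the number of blocks whose state is not a symmetric tensor. The symmetric tensors of a block have dimension $b^2+1$. By the min-max principle, both ranks are at most
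\[
(b^2+1)^{L^2/b^2}\,\bigl(1+L^22^{b^2}\bigr)^{C/\gamma_b}\,2^{2bL}.
\]
Since $b$ is arbitrary, they are bounded by some $n_\delta=\exp(o(\delta^{-2}))$.

\step{3}{Transversality}
Fix $E_0<E_0'<E_1<\min\{E_*,2\pi+I/2\}$. Let $\epsilon_{k,i}(\lambda)$ be the ordered eigenvalues of $\tilde E^\lambda$ on the range of $\cP_k$. Each varies by $O(\delta)$ for $|\lambda|\le\delta^3$. We retain those with $\epsilon_{k,i}(0)\le E_0'$, of which there are at most $n_\delta$. They are Lipschitz, and almost everywhere $\epsilon_{k,i}'=\la\phi,\hat Q\phi\ra$ for a corresponding unit eigenvector $\phi=\cP_k\phi$.

By \eqref{eq:decouple}, $\|(\hat E-\epsilon_{k,i})\phi\|=O(\delta)$. So $\la\phi,\hat E\phi\ra\le E_1$, and Theorem~\ref{thm:2}(3) applies to any sequence of such vectors. Let $I_k\ge0$ be the infimum of $E_h$ in degree $k$ on $\T$, so that $I_{-1}=I$. Proposition~\ref{prop:limit} gives $\liminf\la\phi,(\hat E\pm4\pi\hat Q)\phi\ra\ge I_k\pm4\pi k$. Uniformly over the retained eigenvalues, we conclude
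\[
4\pi|\epsilon_{k,i}'-k|\le E_1-I_k+o(1).
\]
For $k\ne-1$ this implies
\[
\operatorname{sgn}(k+1)\,(\epsilon_{k,i}'-\epsilon_{-1,j}')\ge1-\frac{2E_1-I}{4\pi}-o(1),
\]
and the right side is bounded below by a positive constant. Hence the set of $\lambda$ for which some such pair satisfies $|\epsilon_{k,i}-\epsilon_{-1,j}|\le2\sqrt\kappa$ has measure $O(n_\delta^2\sqrt\kappa)$. This is the exceptional set.

\step{4}{Conclusion}
Let $\lambda$ be non-exceptional, and let $\psi$ be a unit eigenvector of $\hat E^\lambda$ with eigenvalue $\epsilon\le E_0$. Then $\|(\tilde E^\lambda-\epsilon)\psi\|\le\kappa$. The number $\epsilon$ has distance at least $\sqrt\kappa$ from the spectrum of $\tilde E^\lambda$ on the range of $\cP_{-1}$, or from the spectrum on its complement. So one of $\|\cP_{-1}\psi\|$ and $\|(1-\cP_{-1})\psi\|$ is at most $\sqrt\kappa$.

Choose an orthonormal eigenbasis of the range of $\one(\hat E^\lambda\le E_0)$. Let $\Pi_{\rm sk}$ project onto the span of the basis vectors of the second kind. Then
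\[
\|\Pi_{\rm sk}-\cP_{-1}\one(\hat E^\lambda\le E_0)\|\le\sqrt{n_\delta\kappa}.
\]
For $\m$ as in the theorem, \eqref{eq:variance} gives $\|(1-\Pi_{\rm sk})\Omega_{\m}\|=O(\delta)$, and the evolution preserves this norm. This proves the last claim. Such a map exists because $I<E_0$, and so $\Pi_{\rm sk}\ne0$.
\end{proof}

\appendix

\section{Cut-off lemma}

We use the averaged projection of Hardt, Kinderlehrer and Lin \cite{HKL}.

\begin{lemma}\label{lem:cutoff}
Let $\bs v$ be an $H^1_{\rm loc}$ map into the closed unit ball of $\R^3$, with $|\bs v|=1$ outside a bounded set $U$. There is an $\St$-valued map $\bs w\in H^1_{\rm loc}$ that equals $\bs v$ wherever $|\bs v|=1$, such that $D(\bs w;U)\lesssim D(\bs v;U)$ and $|\bs w-\e_3|\lesssim|\bs v-\e_3|$. The constants are universal.
\end{lemma}

\begin{proof}
For $|a|<\frac12$ let $\pi_a(y)$ be the point where the ray from $a$ through $y$ meets $\St$. This map fixes $\St$ and satisfies $|\nabla\pi_a(y)|\lesssim|y-a|^{-1}$. In particular, $|\pi_a(y)-\e_3|\lesssim|y-\e_3|$. The function $|y-a|^{-2}$ is integrable in $a$, uniformly in $y$. By Fubini's theorem there is $a$ such that $\bs w=\pi_a\circ\bs v$ has the stated properties.
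\end{proof}

The cut-off in Section~\ref{sec:compactness} is obtained from $\bs v=\e_3+\chi(\m-\e_3)$ and $U=Z$. Here $0\le\chi\le1$, $\chi=1$ on $S_R$, $\chi=0$ outside $S_{R+1}$, and $|\nabla\chi|\le2$. Recall that $|\m-\e_3|^2=2(1-m_3)$.

\section{Construction of a polynomial charge}

\begin{lemma}\label{lem:charge}
Suppose $h>h_c$ and $E<4\pi$. There are a probability density $\rho\in C_c^\infty(B_{1/2})$ and a real polynomial $f$ such that \eqref{eq:F} satisfies $|F(\m)-Q(\m)|\le E_h(\m)/(16\pi)$ whenever $E_h(\m)\le E$. This holds on $\M$, and on $H^1(\T;\St)$ for all $\ell\gg1$.
\end{lemma}

\begin{proof}
\step{1}{Mollifications have no zeros}
Let $\rho^0=\pi^{-1}(1+|x|^2)^{-2}$. As in Hersch's center of mass argument, we use the Poincar\'e inequality on $\St$. In stereographic coordinates it reads
\[
D(\bs v)\ge4\pi\Bigl(1-\Bigl|\int\rho^0\bs v\Bigr|^2\Bigr)\qquad\text{for }\bs v:\R^2\to\St.
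\]
Choose a radial probability density $\rho^1\in C_c^\infty$ with $\|\rho^1-\rho^0\|_{L^1}^2<1-E/(4\pi)$, and let $\rho_r=r^{-2}\rho^1(\cdot/r)$. We claim that there are $b,r_0>0$ such that $|\rho_r*\m|\ge b$ everywhere, whenever $r\le r_0$ and $E_h(\m)\le E$.

Otherwise, after translations, there are $r_k\to0$ and $\m_k$ with $E_h(\m_k)\le E$ such that $\bs v_k=\m_k(r_k\cdot)$ satisfies $\int\rho^1\bs v_k\to0$. By \eqref{eq:coercive}, a subsequence converges weakly in $H^1_{\rm loc}$ to a map $\bs v$ with $\int\rho^1\bs v=0$. Thus $D(\bs v)>E$.

By the pigeonhole principle there are radii $r_k\ll s_k\ll1$ with $D(\m_k;B_{2s_k}\setminus B_{s_k})\to0$. On this annulus, interpolate between $\m_k$ and a unit vector closest to its mean. Poincar\'e's inequality and Lemma~\ref{lem:cutoff} give a map $\tilde\m_k$ that equals $\m_k$ outside $B_{2s_k}$ and has $D(\tilde\m_k;B_{2s_k})\to0$. The terms $H$ and $V$ contribute $o(1)$ on $B_{2s_k}$. Since $E_h(\tilde\m_k)\ge0$, we reach the contradiction
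\[
E\ge E_h(\m_k)\ge E_h(\tilde\m_k)+D(\bs v)-o(1)\ge D(\bs v)-o(1).
\]

\step{2}{Approximation}
Take $\rho=\rho_r$ with $r\le r_0$ so small that its support lies in $B_{1/2}$. By Step~1, letting the radius tend to zero deforms $\bs u/|\bs u|$ into $\m$, continuously in $H^1$. So the two maps have the same degree. Let $\zeta\in C_c^\infty((-1,0))$ with $\int\zeta=2$. The degree formula gives
\[
Q(\m)=\frac1{4\pi}\int\zeta(u_3/|\bs u|)\,|\bs u|^{-3}\,\omega(\bs u)\,dy.
\]
On the compact set $b\le|\bs u|\le1$, the quotient $\zeta(u_3/|\bs u|)/(4\pi|\bs u|^3(1-u_3))$ is a continuous function of $(|\bs u|^2,u_3)$. Approximate it within $\eps$ by a polynomial $f$. Then $|F(\m)-Q(\m)|\le2\eps D(\m)$, and the claim follows from \eqref{eq:coercive} for small $\eps$.
\end{proof}

\end{document}
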